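\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Graded group $C^*$-algebras and decomposition rank}
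\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a two-generated, torsion-free, elementary amenable group of infinite Hirsch length whose $C^*$-algebra has decomposition rank one. Thus, for finitely generated groups, finite decomposition rank does not imply virtual nilpotence, and finite nuclear dimension does not imply finite Hirsch length. The algebra carries a circle action whose fixed point algebra is the unitization of the Razak--Jacelon algebra. We realize this unitization as the $C^*$-algebra of a simple amenable group.
\end{abstract}
\maketitle

\section{Introduction}

The rank of a free abelian group is visible in its $C^*$-algebra: the spectrum of $C^*(\Z^n)$ has covering dimension $n$. Covering dimension has two standard extensions to nuclear $C^*$-algebras, the decomposition rank $\dr$ of Kirchberg and Winter \cite{KW} and the nuclear dimension $\dimnuc$ of Winter and Zacharias \cite{WZ}. They satisfy $\dimnuc\le\dr$, and both are central to the classification program. One would like to know what they measure when applied to the $C^*$-algebra of an amenable group.

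Eckhardt and McKenney \cite{EM} proved that finitely generated nilpotent groups have $C^*$-algebras of finite nuclear dimension. Eckhardt, Gillaspy and McKenney \cite{EGM} obtained finite decomposition rank for all finitely generated virtually nilpotent groups, and Eckhardt and Wu \cite{EW} obtained finite nuclear dimension for all virtually polycyclic groups. By contrast, it follows from work of Giol and Kerr \cite{GK} that $C^*(\Z\wr\Z)$ has infinite nuclear dimension. Eckhardt and Wu went on to make a conjecture relating finite nuclear dimension to finite Hirsch length, together with a parallel conjecture for decomposition rank, and verified them for a further class of elementary amenable groups. Our concern is with the direction which leads from the algebra back to the group. We formulate it as follows.

\begin{question}\label{question}
Let $G$ be a finitely generated elementary amenable group.
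\begin{enumerate}
\item If $\dr C^*(G)<\infty$, must $G$ be virtually nilpotent?
\item If $\dimnuc C^*(G)<\infty$, must $G$ have finite Hirsch length?
\end{enumerate}
\end{question}

In this paper we answer both parts negatively, with a single group. Theorem~\ref{mainthm3} provides a two-generated, torsion-free, elementary amenable group $G$ which contains $\Z^n$ for every $n$ and satisfies
\[\dr C^*(G)=\dimnuc C^*(G)=1.\]
These are the same values as for $G=\Z$.

Our use of a $\Z$-grading follows the viewpoint of Brown, Fuller, Pitts and Reznikoff \cite{BFPR}. To identify a graded $C^*$-algebra, they impose structure only on the part of degree zero, and reach the rest of the algebra through homogeneous normalizers. In their work the structure is a Cartan subalgebra and the outcome is a twisted groupoid. Gradings appear here at two scales. At the small scale, the $C^*$-algebra of a virtually abelian group is graded by a finite group, with commutative part of degree zero. The action of the homogeneous normalizers on the spectrum of that part controls the irreducible representations. This lets us build an increasing union $N$ of torsion-free virtually abelian groups for which $C^*(N)$ is the unitization of the Razak--Jacelon algebra $\W$ (Theorem~\ref{mainthm1}). At the large scale, $C^*(N)$ is itself the part of degree zero. We find an automorphism $\alpha$ such that a single $\alpha$-orbit generates $N$ (Theorem~\ref{mainthm2}), and put $G=N\rtimes_\alpha\Z$. The $\Z$-grading of $C^*(G)$ then yields an essential extension
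\begin{equation}\label{introext}
0\longrightarrow\W\longrightarrow C^*(G)\longrightarrow C(\T)\longrightarrow 0,
\end{equation}
from which we compute the decomposition rank. Our proofs do not invoke the reconstruction theorems of \cite{BFPR}.

The group $N$ is a torsion-free relative of Hall's universal locally finite group \cite{Hall}. Locally finite groups whose $C^*$-algebras have very few ideals were studied by Belyaev, Grigorchuk and Shumyatsky \cite{BGS}; those algebras are AF. Curda, Hua and Slutsky \cite{CHS} recently used torsion-free acyclic amenable groups, as factors in infinite free products, to give the first torsion-free groups which are not $C^*$-superrigid. Acyclicity is important for us too, and we return to superrigidity in Example~\ref{ex:fg}. Our results do not address whether finite Hirsch length implies finite nuclear dimension, and they leave Question~\ref{question} open for solvable groups and for finitely presented groups.

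Section~\ref{prelim} lists the results we quote. We construct $N$ in Section~\ref{weighted} and identify its $C^*$-algebra in Section~\ref{degzero}. The automorphism $\alpha$ is produced in Section~\ref{auto}, and Section~\ref{analysis} contains the computation of the decomposition rank. Two examples follow in Section~\ref{examples}.

\section{Preliminaries}\label{prelim}

\subsection{Group $C^*$-algebras and gradings}
We only form $C^*$-algebras of countable amenable groups. For such a group $B$, let $\tau$ be the canonical faithful trace on $C^*(B)$, and let $I(B)$ be the kernel of the trivial representation. Thus $C^*(B)$ is the unitization $I(B)^+$. The normalized trace of a matrix is written $\tr$.

A surjective homomorphism $B\to S$ with kernel $A$ grades $C^*(B)$ by $S$. The part of degree zero is $C^*(A)$, there is a faithful conditional expectation $\Phi_0$ onto it, and the elements of $B$ are homogeneous unitaries which normalize it. When $A$ is abelian this is the setting of \cite[Appendix~A]{BFPR}. When $S=\Z$, the algebra $C^*(A)$ is the fixed point algebra of a circle action.

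We use the permanence properties in \cite[Section~3]{KW}. The condition $\dr\le 1$ passes to hereditary subalgebras, direct sums, unitizations and inductive limits, and it holds for $C_0(Y)$ when $Y$ is second countable and $\dim Y\le1$. Nuclear dimension does not increase on passing to a quotient \cite{WZ}.

\subsection{The Razak--Jacelon algebra}
A $C^*$-algebra is \emph{monotracial} if it has a unique tracial state and every densely defined lower semicontinuous trace on it is bounded. The algebra $\W$ of \cite{Jac} is simple, separable, nuclear, monotracial, stably projectionless and $KK$-equivalent to $0$, and $\dr\W=1$. An automorphism of $\W$ is \emph{strongly outer} if its extension to the weak closure of $\W$ in the tracial representation is outer.

\begin{thm}\label{Wfacts}
Let $A$ be a simple, separable, nuclear, monotracial $C^*$-algebra.
\begin{enumerate}
\item \textup{(\cite{CE,EGLN})} If $A$ is $\mathcal Z$-stable and $KK$-equivalent to $0$, then $A\cong\W$.
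\item \textup{(\cite{CE,EGLN}; see also \cite{Naw23})} $A\otimes\W\cong\W$.
\item \textup{(\cite{Naw19})} Any two automorphisms of $\W$ all of whose non-zero powers are strongly outer are outer conjugate.
\end{enumerate}
\end{thm}

Lin and Ng \cite{LN} classify essential extensions by $\W$ of a separable nuclear $C^*$-algebra $A$ which satisfies the UCT and embeds in $\W$. Up to unitary equivalence, such an extension is determined by its class in $KK(A,M(\W)/\W)\cong\operatorname{Hom}(K_0(A),\R)$. A positive element of $\W$ of norm one has spectrum $[0,1]$, so $C_0(\R)$ embeds in $\W$. As $K_0(C_0(\R))=0$, we have the following special case.

\begin{thm}[\cite{LN}]\label{LinNg}
Up to isomorphism there is at most one $C^*$-algebra which has an essential ideal isomorphic to $\W$ with quotient isomorphic to $C_0(\R)$.
\end{thm}

\subsection{Order zero maps}
Order zero maps will always be completely positive and contractive, and $\precsim$ denotes Cuntz subequivalence.

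\begin{thm}[\cite{CLS}]\label{tracialZ}
Let $A\neq\C$ be simple, separable and nuclear. Suppose that for every finite $\mathcal F\subseteq A$, $\eps>0$, $n\ge1$ and non-zero $a,b\in A_+$ there is an order zero map $\phi\colon M_n\to A$ such that
\[(b(1-\phi(1))b-\eps)_+\precsim a\]
and $\|[\phi(c),f]\|<\eps$ for all $f\in\mathcal F$ and all contractions $c\in M_n$. Then $A$ is $\mathcal Z$-stable.
\end{thm}

The next lemma is a well-known device; compare \cite[Section~2]{Win}.

\begin{lemma}\label{combine}
Let $\psi_1,\dots,\psi_m$ be order zero maps from $M_n$ into a unital $C^*$-algebra $A$, with commuting ranges. Then there is an order zero map $\phi\colon M_n\to A$ with $1-\phi(1)=\prod_i(1-\psi_i(1))$.
\end{lemma}

\begin{proof}
By induction it is enough to treat $m=2$, with $\phi$ taking values in the unital algebra generated by the two ranges. Let $E=\{f\in C([0,1],M_n):f(0)\in\C1\}$. The maps $\psi_1,\psi_2$ induce a unital $*$-homomorphism on $E\otimes E$. This algebra consists of the continuous $f\colon[0,1]^2\to M_n\otimes M_n$ with $f(s,0)\in M_n\otimes1$ and $f(0,t)\in1\otimes M_n$. Choose a continuous path $(\rho_\theta)_{\theta\in[0,1]}$ of unital embeddings $M_n\to M_n\otimes M_n$ with $\rho_0(c)=c\otimes1$ and $\rho_1(c)=1\otimes c$. The formula $\phi(c)(s,t)=(s+t-st)\rho_{t/(s+t)}(c)$, with value $0$ at the origin, defines an order zero map into $E\otimes E$. It satisfies $1-\phi(1)=(1-s)(1-t)$.
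\end{proof}

\section{Weighted Bieberbach groups}\label{weighted}

A \emph{Bieberbach group} is a finitely generated, torsion-free, virtually abelian group. In this section we assemble these groups into a homogeneous group $N$. An isomorphism between subgroups of a Bieberbach group need not become a conjugation in any larger one; consider $\Z\to2\Z$. We therefore record extra data.

\subsection{Weights}
Let $B$ be finitely generated and virtually abelian. A \emph{lattice} in $B$ is a free abelian subgroup $L$ of finite index. The vector space $V(B)=L\otimes\Q$ does not depend on $L$, and is functorial in $B$. Conjugation makes $B$ act on it through a finite group.

\begin{definition}
A \emph{weight} on $B$ is a finitely supported function $\mu\colon V(B)^*\setminus\{0\}\to\Q_{\ge0}$ which is invariant under $B$ and under $f\mapsto-f$. It is \emph{faithful} if its support spans $V(B)^*$. Its pullback along a homomorphism $\sigma\colon A\to B$ is
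\[(\sigma^*\mu)(\varphi)=\sum_{f\circ V(\sigma)=\varphi}\mu(f)\qquad(\varphi\ne0).\]
A \emph{weighted group} is a Bieberbach group $B$ with a faithful weight $\mu_B$. An \emph{embedding} of weighted groups is an injective homomorphism $\sigma\colon A\to B$ with $\sigma^*\mu_B=\mu_A$; we then call $B$ an \emph{enlargement} of $A$.
\end{definition}

Every Bieberbach group has a faithful weight, by averaging, and subgroups of weighted groups are weighted by pullback. We give $A\times B$ the sum of the pullbacks of $\mu_A$ and $\mu_B$. We will also use two further constructions.

First, let $\Omega$ be a finite set. A finitely generated subgroup of $\Q\wr\Sym(\Omega)=\Q^\Omega\rtimes\Sym(\Omega)$ is virtually abelian. It has a faithful \emph{standard weight}, which counts the restrictions of the coordinate functionals of $\Q^\Omega$ and of their negatives.

Second, let $B$ be weighted and let $B^M\rtimes\Z$ be the Bieberbach group in which the generator $z$ of $\Z$ acts by $(zbz\inv)_i=b_{i+1}$, for $i\in\Z/M$. The element $z^M$ is central, and $V(B^M\rtimes\Z)=V(B)^M\oplus\Q$. Unless we say otherwise, we put the weight $\mu_B/M$ on each copy of $V(B)$ and any faithful weight on $\Q$. Then, for any $\gamma_i\in B$, the map
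\begin{equation}\label{diag}
\Delta\colon B\to B^M\rtimes\Z,\qquad\Delta(b)=(\gamma_ib\gamma_i\inv)_{i\in\Z/M},
\end{equation}
is an embedding.

\subsection{A homogeneous group}
Our first lemma removes torsion without disturbing conjugacy. It is a variant of the Magnus embedding.

\begin{lemma}\label{lift}
Let $Q$ be a finitely generated virtually abelian group with a faithful weight, and let $B\le Q$ be torsion-free. Then $B$ has an enlargement $B'$ with the following property. For each $q\in Q$ there is $\tilde q\in B'$ such that $\tilde qb\tilde q\inv=qbq\inv$ whenever $b$ and $qbq\inv$ both lie in $B$.
\end{lemma}

\begin{proof}
We begin by placing $B$ in a torsion-free subgroup of finite index. Let $L$ be a normal lattice in $Q$, of index $e$. Choose $m\ge1$ with $mL\cap B\subseteq e(L\cap B)$, and put $B_1=B\cdot mL$. Suppose that $bl$ has finite order, where $b\in B$ and $l\in mL$. Then $(bl)^e=1$, so $b^e\in mL\cap B$, and $b^e=v^e$ for some $v\in L\cap B$. Since $b$ commutes with $v^e$ and $L$ is torsion-free, $b$ commutes with $v$. Hence $(bv\inv)^e=1$ and $b=v$. Now $bl\in L$, so $bl=1$. Thus $B_1$ is torsion-free.

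Let $X=Q/B_1$, with base point $o$. This set is finite, and finite subgroups of $Q$ act freely on it. Define $\partial\colon\Z[X\times X]\to\Z[X]$ by $\partial(x,y)=y-x$, and let
\[B'=\{(c,q)\in\Z[X\times X]\rtimes Q:\partial c=qo-o\}.\]
This is a finitely generated virtually abelian group containing $B$ as $\{(0,b):b\in B\}$. Suppose that $(c,q)\in B'$ has prime order $p$. Then $q$ has order $p$ and $(1+q+\dots+q^{p-1})c=0$. As $\gen q$ acts freely on $X\times X$, we can write $c=(q-1)c'$. It follows that $\partial c'-o$ is $q$-invariant. Its coefficients sum to $-1$, whereas those of a $q$-invariant element of $\Z[X]$ sum to a multiple of $p$. This contradiction shows that $B'$ is torsion-free.

The natural map $B'\to Q\times(\Q\wr\Sym(X\times X))$ is injective. Give $B'$ the sum of the pullbacks of the weight of $Q$ and of the standard weight. This weight is faithful. It restricts to $\mu_B$, because $B$ has finite image in the second factor. Finally put $\tilde q=((o,qo),q)$. If $b$ and $b'=qbq\inv$ lie in $B$, then $b'\tilde q=((o,qbo),qb)=\tilde qb$.
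\end{proof}

\begin{prop}\label{conjugate}
Let $B$ be a weighted group, $H\le B$, and $\sigma\colon H\to B$ an embedding. Then $\sigma$ is implemented by conjugation in some enlargement of $B$.
\end{prop}

\begin{proof}
We first find a normal lattice $L$ in $B$ with $H\cap L=\sigma\inv(L)$. Start with any normal lattice $L'$, and let $L''=H\cap L'\cap\sigma\inv(L')$, a lattice in $H$. Since $\mu_H$ is faithful, there is $n\ge1$ such that
\[L_0=\{v\in V(H):\varphi(v)\in n\Z\text{ for all }\varphi\in\supp\mu_H\}\]
is contained in $L''$. Put $L=\{l\in L':f(l)\in n\Z\text{ for all }f\in\supp\mu_B\}$. The inclusion and $\sigma$ both pull $\mu_B$ back to $\mu_H$, so $H\cap L=L_0=\sigma\inv(L)$.

Choose an integer $c\ge1$ making $c\mu_B$ integer-valued, and let $f_1,\dots,f_k$ be a list in which each $f$ appears $c\mu_B(f)$ times. Let $Z$ be the disjoint union over $j$ of the quotients of $B\times\Q$ by the relations $(bl,r)\sim(b,f_j(l)+r)$, $l\in L$. The groups $B$ and $\Q$ have commuting actions on $Z$, the second is free, and $\Omega=Z/\Q$ is finite. The bijections of $Z$ commuting with $\Q$ form the group $\Q\wr\Sym(\Omega)$, and $B$ injects into it. Every point of $\Omega$ has stabilizer $L$, which translates the fibre over that point by a linear functional. Over $(bL,j)$ this functional is $f_j\circ\Ad b\inv$, so each $f$ occurs at exactly $c[B:L]\mu_B(f)$ points. In particular, the standard weight restricts to $2c[B:L]\mu_B$.

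Now $H\times\Q$ acts on $Z$ in two ways, through the inclusion and through $\sigma$. In both cases each point of $\Omega$ has stabilizer $L_0$ in $H$, and so is labelled by a functional $\varphi\in V(H)^*$. A non-zero label $\varphi$ occurs $c[B:L]\mu_H(\varphi)$ times in both cases, and therefore the label $0$ also occurs equally often. An orbit in $Z$ lies over $[H:L_0]$ points of $\Omega$, and is determined up to isomorphism by the $H$-orbit of its labels. Thus the two actions are isomorphic: some $q\in\Q\wr\Sym(\Omega)$ satisfies $qhq\inv=\sigma(h)$ for all $h\in H$. Apply Lemma~\ref{lift} to $Q=\gen{B,q}$, with the standard weight divided by $2c[B:L]$.
\end{proof}

If $B_1$ and $B_2$ are enlargements of $A$, then applying Proposition~\ref{conjugate} to the two copies of $A$ in $B_1\times B_2$ gives a common enlargement in which these copies agree. There are only countably many weighted groups and embeddings, up to isomorphism. So we may follow Fra\"iss\'e and form a chain of enlargements in which every enlargement of a subgroup of a term is eventually amalgamated. From now on, $N$ denotes the union of this chain. Its finitely generated subgroups are compatibly weighted, inner automorphisms preserve these weights, and the following hold.
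\begin{enumerate}
\item[(N1)] If $A\le N$ is finitely generated and $B$ is an enlargement of $A$, then the inclusion of $A$ extends to an embedding of $B$ in $N$.
\item[(N2)] Every weight-preserving isomorphism between finitely generated subgroups of $N$ is implemented by an element of $N$.
\end{enumerate}
Here (N2) follows from (N1) and Proposition~\ref{conjugate}. The group $N$ is countable, torsion-free and elementary amenable. It contains every Bieberbach group, so it is not finitely generated.

\begin{prop}\label{acyclic}
$H_k(N;\Z)=0$ for all $k\ge1$. In particular, $N$ is perfect.
\end{prop}

\begin{proof}
By the universal coefficient theorem, it suffices to prove this with coefficients in $\Q$ and in each $\mathbb F_p$. Let $B\le N$ be finitely generated.

If $L$ is a lattice in $B$, then $H_k(L;\Q)\to H_k(B;\Q)$ is onto. Listing the functionals of $\mu_L$ with multiplicity, as above, embeds $L$ in a group $A=(m\inv\Z)^d$ carrying a multiple of the standard weight. By (N1) we may assume $L\le A\le N$. The sign changes of the coordinates of $A$ preserve its weight, so they are implemented in $N$. Each basis vector of $H_k(A;\Q)=\bigwedge^k\Q^d$ is negated by a sign change, and hence vanishes in $H_k(N;\Q)$.

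For $\mathbb F_p$ we use an induction of the kind found in \cite{Mather,BDH}. Suppose $H_j(N;\mathbb F_p)=0$ for $0<j<k$. The homology of $B$ is finite-dimensional, so there is a finitely generated $C\le N$ containing $B$ such that $B\to C$ is zero on homology in these degrees. By (N1), embed $C^p\rtimes\Z$ in $N$ so that the diagonal is identified with $C$. Then $B\to N$ factors as $B\to B^p\to C^p\to N$. By the K\"unneth formula, a class $\xi\in H_k(B;\mathbb F_p)$ is sent in $H_k(C^p;\mathbb F_p)$ to the sum of its images under the $p$ coordinate inclusions, since all mixed terms are killed. These inclusions are conjugate in $N$, so the image of $\xi$ is $p$ times a class, and is zero.
\end{proof}

\subsection{Enlargements with almost regular representations}
We need the following consequence of Gluck's character estimates \cite{Glu93,Glu95}. For fixed $n\ge2$ and $\eta>0$, and all large primes $p$, every non-trivial irreducible character $\chi$ of $S=\mathrm{PSL}_n(\mathbb F_p)$ satisfies $|\chi(s)|\le\eta\chi(1)$ for all $s\ne1$. Also $\chi(1)\ge(p-1)/2\ge1/\eta$. Consequently, if a representation $\theta$ of $S$ has finite dimension greater than one and contains the trivial representation exactly once, then
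\begin{equation}\label{gluck}
|\tr\theta(s)|\le2\eta\qquad(s\ne1).
\end{equation}
The construction below is a relative form of the one by which Auslander and Kuranishi \cite{AK} realize finite groups as holonomy groups.

\begin{lemma}\label{mixing}
Let $B$ be a weighted group, $F\subseteq B\setminus\{1\}$ finite, and $\eps>0$. Then $B$ has an enlargement $B'$ such that $|\tr\pi(g)|<\eps$ for all $g\in F$ and all irreducible representations $\pi$ of $B'$ of dimension greater than one.
\end{lemma}

\begin{proof}
Choose a normal lattice $L$ in $B$ which misses $F$, and $\eta>0$ with $2\eta<\min\{\eps,\eps^2\}$. Two copies of the regular representation embed $B/L$ in a group $S=\mathrm{PSL}_n(\mathbb F_p)$ satisfying \eqref{gluck}. Extend $B\to S$ to a surjection $\Gamma\to S$, where $\Gamma$ is the free product of $B$ with a finitely generated free group. Let $K$ be the kernel, and put
\[B'=\Gamma/[K,K],\qquad A=K/[K,K].\]
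By the Kurosh subgroup theorem, $K$ is the free product of a free group and of conjugates of $L$, one for each coset of $B/L$ in $S$. So $A$ is free abelian of finite rank, $B$ injects into $B'$, and $V(B')$ contains the $S$-module induced from $V(B)$. Put the translates of $\mu_B$ on the summands of this induced module, and any faithful invariant weight on an invariant complement. The result is a faithful weight which restricts to $\mu_B$.

To see that $B'$ is torsion-free, let $C\le S$ have prime order $r$, and let $\Gamma_C$ be its preimage in $\Gamma$. We claim that $\Gamma_C\to C\cong\Z/r$ lifts to a homomorphism into $\Z$. By Kurosh's theorem again, it is enough to lift a surjection $H\to\Z/r$ with abelian kernel, where $H$ is a Bieberbach group. If $h\in H$ is outside the kernel, the transfer homomorphism into the kernel sends $h$ to $h^r$, which has infinite order. Thus $H\to\Z/r$ vanishes on the torsion of $H/[H,H]$, and the claim follows. The lift kills $[K,K]$, so every element of $B'$ lying over a generator of $C$ has infinite order. As $A$ is torsion-free, so is $B'$.

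We now use the grading of $C^*(B')$ by $S$, whose part of degree zero is $C(\hat A)$. Let $\pi$ be irreducible; it is finite-dimensional. The points of $\hat A$ occurring in $\pi$ form a single $S$-orbit $O$, and a homogeneous unitary of degree $s$ carries the eigenspace of $\chi\in O$ onto that of $s\chi$. Let $g\in F$, and let $s\neq1$ be its degree. If $|O|>1$, then $|\tr\pi(g)|$ is at most the proportion of points of $O$ fixed by $s$. This is at most $2\eta$, by \eqref{gluck} applied to $\ell^2(O)$. If $|O|=1$, then $A$ acts by scalars, so $\pi\otimes\bar\pi$ is a representation of $S$ containing the trivial one exactly once. When $\dim\pi>1$ we get $|\tr\pi(g)|^2\le2\eta$.
\end{proof}

\begin{cor}\label{mixingN}
Let $B\le N$ be finitely generated, $F\subseteq B\setminus\{1\}$ finite, and $\eps>0$. Then there is a finitely generated $B'\le N$ containing $B$ such that each irreducible representation $\pi$ of $B'$ either is trivial on $B$ or satisfies $|\tr\pi(g)|<\eps$ for all $g\in F$.
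\end{cor}

\begin{proof}
As $N$ is perfect, $B\le[B_1,B_1]$ for some finitely generated $B_1\le N$. Apply Lemma~\ref{mixing} to $B_1$ and use (N1).
\end{proof}

\section{The Razak--Jacelon algebra from a group}\label{degzero}

Here we verify the hypotheses of Theorem~\ref{Wfacts}(1) for $I(N)$. This algebra is the closed union of the subalgebras $I(B)$, where $B\le N$ is finitely generated. Throughout the section, $B$, $B_0$, $B_1$ and $B'$ denote such subgroups.

\begin{lemma}\label{simple}
The algebra $I(N)$ is simple and monotracial, and the group $N$ is simple.
\end{lemma}

\begin{proof}
Let $a\in I(B_0)$ be positive and non-zero, and let $B\ge B_0$. Approximating $a$ by an element of $\C[B_0]$ and applying Corollary~\ref{mixingN}, we find $B'\ge B$ such that every irreducible representation $\pi$ of $B'$ satisfies
\begin{equation}\label{dichotomy}
\pi(I(B))=0\quad\text{or}\quad\tr\pi(a)\ge\tau(a)/2>0.
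\end{equation}
Hence the ideal of $C^*(B')$ generated by $a$ contains $I(B)$. Every non-zero ideal of $I(N)$ contains such an element $a$, for some $B_0$, so $I(N)$ is simple. If $N_0$ were a non-trivial proper normal subgroup of $N$, the kernel of $C^*(N)\to C^*(N/N_0)$ would be a non-zero proper ideal of $I(N)$. Thus $N$ is simple.

Let $\sigma$ be a densely defined lower semicontinuous trace on $I(N)$. It is finite on $(c-\delta)_+$ for all $c\ge0$ and $\delta>0$. So its restriction to each $I(B')$ is densely defined, and we may fix $a$ as above with $\sigma(a)<\infty$. As $I(B')$ is separable and of type~I, the restriction is an integral of the traces of irreducible representations \cite[\S8.8]{Dix}. By \eqref{dichotomy}, $\sigma(c)\le2\sigma(a)/\tau(a)$ for every positive contraction $c\in I(B)$. The bound does not depend on $B$, so $\sigma$ is bounded by lower semicontinuity.

Finally, a tracial state on $I(N)$ extends to a tracial state $\sigma$ on $C^*(N)$. On each $C^*(B')$ it lies in the closed convex hull of the functionals $\tr\circ\pi$ with $\pi$ irreducible. Corollary~\ref{mixingN} therefore gives $|\sigma(g)-\sigma(h)|\le2\eps$ for all $g,h\ne1$ and all $\eps>0$. Thus $\sigma$ is a linear combination of $\tau$ and the trivial representation, and on $I(N)$ it is a multiple of $\tau$.
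\end{proof}

A subgroup commuting with $B$ supplies order zero maps commuting with $C^*(B)$, but we can only expect these to vanish in its trivial representation. The next proof uses (N2) to show that the resulting remainder is small.

\begin{lemma}\label{Zstable}
$I(N)$ is $\mathcal Z$-stable.
\end{lemma}

\begin{proof}
We check the condition of Theorem~\ref{tracialZ}. After perturbing $\mathcal F$ and $b$, decreasing $\eps$, and replacing $a$ by a non-zero element Cuntz below it, we may assume that $\mathcal F$, $a$ and $b$ lie in some $I(B)$.

The group $K=\Z^{2n}\rtimes\Z$ has an irreducible representation of dimension $2n$, which maps $I(K)$ onto $M_{2n}$. Since the cone over $M_n$ is projective \cite{Lor}, there is an order zero map $M_n\to I(K)$ of norm one. Functional calculus then gives an order zero map $\psi\colon M_n\to I(K)$ and a non-zero positive contraction $y\in I(K)$ such that $r=1-\psi(1)$ satisfies $ry=0$. Fix a faithful weight on $K$. Subscripts will indicate copies of $K$ and of the objects $\psi$, $r$, $y$.

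By (N1), embed $B\times K_0$ in $N$ over $B$. Then $ay_0\ne0$. By simplicity there are $B_1\ge B\times K_0$ and $v_1,\dots,v_m\in I(B_1)$ with
\[\Big\|b^2-\sum_{i=1}^mv_i^*ay_0v_i\Big\|<\eps.\]
Next embed $B_1\times K_1\times\dots\times K_m$ in $N$ over $B_1$. Lemma~\ref{combine} gives an order zero map $\phi$ into $C^*(K_1\times\dots\times K_m)$ with $1-\phi(1)=R$, where $R=r_1\cdots r_m$. The trivial representation kills $\phi(1)$, so $\phi$ takes values in $I(N)$. Its range commutes with $C^*(B_1)$, and in particular with $\mathcal F$. Multiplying the last estimate by $R$, we obtain
\begin{equation}\label{remainder}
(b(1-\phi(1))b-\eps)_+\precsim\sum_{i=1}^mv_i^*(ay_0R)v_i\precsim(ay_0R)\otimes1_m.
\end{equation}

The automorphism of $B\times K_0\times\dots\times K_m$ which fixes $B$ and cyclically permutes the other factors preserves the weight. By (N2), the elements $ay_i\prod_{j\ne i}r_j$, for $0\le i\le m$, are all unitarily equivalent to $ay_0R$. They are mutually orthogonal because $r_iy_i=0$, and their sum is at most $a$. So the right-hand side of \eqref{remainder} is Cuntz below $a$.
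\end{proof}

We can now identify the algebra which will serve as the part of degree zero.

\begin{thm}\label{mainthm1}
The group $N$ is simple, torsion-free and elementary amenable, and $I(N)\cong\W$. Thus $C^*(N)\cong\W^+$.
\end{thm}

\begin{proof}
Since $N$ is amenable and torsion-free, the theorem of Higson and Kasparov \cite{HK} identifies $K_*(C^*(N))$ with the $K$-homology of the classifying space of $N$. By Proposition~\ref{acyclic} and the Atiyah--Hirzebruch spectral sequence, this is the $K$-homology of a point. Hence $K_*(I(N))=0$. As an inductive limit of separable type~I algebras, $I(N)$ is nuclear and satisfies the UCT, so it is $KK$-equivalent to $0$. Now combine Lemmas~\ref{simple} and~\ref{Zstable} with Theorem~\ref{Wfacts}(1).
\end{proof}

\section{An automorphism with a generating orbit}\label{auto}

Fix $x\in N\setminus\{1\}$ for the whole of this section. We will construct an automorphism under which the orbit of $x$ generates $N$, as a pointwise limit of inner automorphisms.

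Write $C(A)$ for the centralizer of $A$ in $N$. For finitely generated $A_1,A_2\le N$, write $A_1\perp A_2$ if they commute and multiplication $A_1\times A_2\to N$ is a weight-preserving injection. This relation passes to subgroups.

\begin{lemma}\label{perp}
\begin{enumerate}
\item If $A\le N$ is finitely generated, then there is $g\in N$ with $gAg\inv\perp A$ and $g^2\in C(A)$.
\item If $A_1\perp A_2$, then $C(A_1)$ and $C(A_2)$ generate $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), weight $A^2\rtimes\Z$ using $\mu_A$ on each factor, identify $A$ with the first factor, and apply (N1). For (2), let $b\in N$. By (N1) there is a weighted copy $A_2'$ of $A_2$ with $A_2'\perp\gen{A_1,b}$. By (N2), applied to $A_1A_2\cong A_1A_2'$, there is $s\in C(A_1)$ with $sA_2s\inv=A_2'$. Then $b\in sC(A_2)s\inv$.
\end{proof}

\begin{definition}
Let $D\le N$ be a finitely generated subgroup containing $x$, and let $t\in N$. The pair $(D,t)$ is \emph{flexible} if some positive power of $t$ lies in $C(D)$ and $\gen{t,C(D)}=N$.
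\end{definition}

The coset $tC(D)$ consists of the elements which conjugate $D$ in the same way as $t$. By Lemma~\ref{perp}(2), the condition $\gen{t,C(D)}=N$ holds as soon as $\gen{t,C(D)}$ contains some $\lambda$ with $\lambda D\lambda\inv\perp D$. In particular, Lemma~\ref{perp}(1) provides a flexible pair with $D=\gen x$.

The next proof isolates coordinates in a product by spacing markers irregularly and taking commutators. This idea goes back to the embedding theorem of B.\,H. and H.~Neumann \cite{NN}.

\begin{prop}\label{step}
Let $(D,t)$ be flexible, and let $B\le N$ be a finitely generated subgroup containing $D$. Then there are $z\in tC(D)$ and $n\ge1$ such that, with $x_k=z^kxz^{-k}$,
\[H=\gen{x_k:|k|\le n}\quad\text{and}\quad D'=\gen{x_k:|k|\le n+1},\]
we have $B\le H$ and the pair $(D',z)$ is flexible.
\end{prop}

\begin{proof}
Put $T=tC(D)$. A \emph{walk} is a sequence $(\gamma_i)$ in $N$ with $\gamma_i\inv\gamma_{i+1}\in T$; left translates of walks are walks. Suppose $Q=\gen{t,\Sigma}$ with $\Sigma\subseteq C(D)$. Then the semigroup generated by $Q\cap T$ is $Q$. Indeed, choose $k\ge2$ with $t^k\in C(D)$. The semigroup contains $t$ and $t^{1-k}$, hence $t\inv$, and hence $Q\cap C(D)$. So any two points of $Q$ are joined by a walk of positive length inside $Q$. This applies to $Q=N$, and to finitely generated groups $Q$ containing any prescribed finite set.

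\smallskip\noindent\emph{Step 1: two closed walks.}
Choose a closed walk $\eta$ of length $m\ge1$ with $\eta_0=1$, and extend it periodically to $\Z$. Since $N$ is infinite and simple, $x$ has infinitely many conjugates. So there is a closed walk $\beta$ with $\beta_0=1$, of length divisible by $m$, such that
\[e_k=(\beta_kx\beta_k\inv)(\eta_kx\eta_k\inv)\inv\]
is not always trivial. Let $k_-$ and $k_+$ be the first and last indices with $e_k\ne1$, and write $e_\pm=e_{k_\pm}$.

Choose a finite $\Sigma\subseteq C(D)$, put $Q=\gen{t,\Sigma}$, and let $P$ be the normal closure of $x$ in $Q$. Since $N$ is simple and perfect, we can take $\Sigma$ so large that $Q$ contains $B$ and the points of $\eta$ and $\beta$, that $B\le P$ and $x\in[P,P]$, and that $x$ lies in the normal closure in $Q$ of each of $e_+$ and $e_-$. Then $P$ is perfect, and is the normal closure of either of $e_\pm$. It is finitely generated, so there is a finite set $F\subseteq Q$ with
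\begin{equation}\label{Pgen}
P=\gen{qe_+q\inv:q\in F}=\gen{qe_-q\inv:q\in F}.
\end{equation}

\smallskip\noindent\emph{Step 2: a long closed walk.}
Choose $g\in N$ with $gQg\inv\perp Q$, and a closed walk $1=c_0,c_1,\dots,c_r=1$ in $N$ passing through $g$. We build a closed walk from pieces, called \emph{events}. A \emph{tour} based at $c$ is the following list of $3|F|+1$ events. For each $q\in F$ in turn, walk inside $cQ$ to $cq$, then traverse $cq\beta$, then traverse $cq\beta$ again. Finally walk inside $cQ$ back to $c$. For $j=0,\dots,r-1$, perform five tours based at $c_j$, followed by the single step from $c_j$ to $c_{j+1}$, which also counts as an event.

Let $w\ge m$ bound the lengths of all the events. After the $\nu$th event insert a \emph{rest}: repeat $\eta$, translated to the current point, for exactly $\ell+10wm\nu$ steps. Here $\ell$ is a multiple of $m$, very large compared with all the data chosen so far. This gives a closed walk $(\gamma_i)_{i\in\Z/M}$, which we also regard as a periodic sequence. The gaps between the starting times of consecutive events are all $\ell+O(1)$, and any two gaps within one period differ by more than $4w$.

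The times from the arrival at $c_j$ until the departure for $c_{j+1}$ form the $j$th \emph{region}. The regions partition $\Z/M$, and $\gamma_i\in c_jQ$ throughout the $j$th region. Put $n=2(3|F|+1)\ell$. A tour, with its rests, has length $n/2+O(1)$. Therefore:
\begin{enumerate}
\item[(a)] for every $i$, the interval $[i-n,i+n]$ contains a whole tour from the region of $i$;
\item[(b)] every region contains an interval of the form $[i-n-1,i+n+1]$.
\end{enumerate}

\smallskip\noindent\emph{Step 3: the element $z$.}
Let $Q_1=\gen{Q,c_1,\dots,c_r}$, and choose $\lambda\in N$ with $\lambda Q_1\lambda\inv\perp Q_1$. By Lemma~\ref{perp}(2), $\lambda$ is a product of finitely many elements of $C(Q)\cup C(gQg\inv)$. Let $Q_2$ be generated by $Q_1$ and these elements. Let $\Delta\colon Q_2\to Q_2^M\rtimes\Z$ be the embedding \eqref{diag} defined by $(\gamma_i)$. By (N1) we may regard $Q_2^M\rtimes\Z$ as a subgroup of $N$, in such a way that $\Delta(q)=q$ for $q\in Q_2$. Let $z$ be the generator of $\Z$. For $d\in D$,
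\[(z\Delta(d)z\inv)_i=\gamma_{i+1}d\gamma_{i+1}\inv=\gamma_itdt\inv\gamma_i\inv=\Delta(tdt\inv)_i,\]
so $z\in tC(D)$. Writing $y_i=\gamma_ix\gamma_i\inv$, we have
\[x_k=(y_{i+k})_{i\in\Z/M}\in Q_1^M.\]

\smallskip\noindent\emph{Step 4: $B\le H$.}
Fix $i$ in the $j$th region, write $c=c_j$, and let $d\in\Z/M$ be non-zero. We claim that
\begin{equation}\label{pairs}
cPc\inv\subseteq\{h_i:h\in H,\ h_{i+d}=1\}.
\end{equation}
Use (a) to fix a tour based at $c$ inside $[i-n,i+n]$. If $a,a'$ are times in this tour, then $h=x_{a-i}x_{a'-i}\inv$ lies in $H$, with $h_i=y_ay_{a'}\inv$ and $h_{i+d}=y_{a+d}y_{a'+d}\inv$. By \eqref{Pgen} it is enough to find, for each $q\in F$, such times with
\begin{equation}\label{times}
y_ay_{a'}\inv=(cq)e_\pm(cq)\inv\quad\text{and}\quad y_{a+d}=y_{a'+d},
\end{equation}
where the sign depends only on $d$.

Let $b_1<b_2$ be the starting times of the two traversals of $cq\beta$ in the tour, and let $b$ be either of them. As long as $b+k$ lies in that traversal or in an adjacent rest, and $k\notin[k_-,k_+]$, we have $y_{b+k}=(cq\eta_k)x(cq\eta_k)\inv$. This expression is $m$-periodic in $k$. So the first equation in \eqref{times} holds with sign $+$ for $(a,a')=(b+k_+,b+k_++m)$, and with sign $-$ for $(a,a')=(b+k_-,b+k_--m)$. The same periodicity gives the second equation for the first choice when $0<d\le2w$, and for the second choice when $-2w\le d<0$.

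Now suppose that $d$ is at distance more than $2w$ from $0$ in $\Z/M$. We use the sign $+$. If the interval $[b+k_++d,\,b+k_++d+m]$ lies inside a rest for $b=b_1$ or for $b=b_2$, then \eqref{times} holds for that $b$. Otherwise both intervals meet events, so there are starting times $p_1,p_2$ of events with $|b_1+d-p_1|\le2w$ and $|b_2+d-p_2|\le2w$. Then $p_2-p_1$ is within $4w$ of the gap $b_2-b_1=\ell+O(1)$. Hence the events starting at $p_1$ and $p_2$ are consecutive. Since distinct gaps differ by more than $4w$, we get $p_1\equiv b_1\pmod M$. This puts $d$ within $2w$ of $0$, a contradiction. So \eqref{pairs} holds.

The subgroups $H_d=\{h\in H:h_{i+d}=1\}$, for $d\ne0$, are normal in $H$. Their intersection therefore contains the iterated commutator $[\cdots[[H_1,H_2],H_3],\dots,H_{M-1}]$. As $P$ is perfect, \eqref{pairs} shows that the $i$th coordinates of the elements of this intersection cover $cPc\inv$. In other words, $H$ contains the copy of $cPc\inv$ supported at the single coordinate $i$. For $b\in B\le P$ we have $\Delta(b)_i=\gamma_ib\gamma_i\inv\in cPc\inv$, because $\gamma_i\in cQ$. This holds for every $i$, so $b=\Delta(b)\in H$.

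\smallskip\noindent\emph{Step 5: $(D',z)$ is flexible.}
The element $z^M$ centralizes $D'$. By (b), there is a coordinate at which $D'$ projects into $Q$, and another at which it projects into $gQg\inv$. An element of $Q_2\cap C(Q)$ placed at the first of these centralizes $D'$, as does an element of $Q_2\cap C(gQg\inv)$ placed at the second. Conjugation by powers of $z$ moves such elements to any coordinate. Hence $\gen{z,C(D')}$ contains the constant tuple $\bar\lambda=(\lambda,\dots,\lambda)$. The weight on $Q_2^M$ is a sum over the coordinates, so $\bar\lambda Q_1^M\bar\lambda\inv\perp Q_1^M$. Thus $\bar\lambda D'\bar\lambda\inv\perp D'$, and $\gen{z,C(D')}=N$.
\end{proof}

Iterating the proposition gives the automorphism we want.

\begin{thm}\label{mainthm2}
There is an automorphism $\alpha$ of $N$ such that $\{\alpha^k(x):k\in\Z\}$ generates $N$. No non-zero power of $\alpha$ is inner.
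\end{thm}

\begin{proof}
Enumerate $N$ as $g_0,g_1,\dots$, and let $(D_0,t_0)$ be flexible. Given $(D_j,t_j)$, apply Proposition~\ref{step} with $B=\gen{D_j,g_j}$ and put $(D_{j+1},t_{j+1})=(D',z)$. The groups $D_j$ increase to $N$, and $\Ad t_{j+1}$ agrees with $\Ad t_j$ on $D_j$. So there is an injective endomorphism $\alpha$ of $N$ which equals $\Ad t_j$ on each $D_j$. In the notation of the $j$th application of the proposition, $\alpha(x_k)=x_{k+1}$ for $|k|\le n+1$. Hence $g_j\in H\le\alpha(N)$, and $\alpha$ is onto. Moreover $x_k=\alpha^k(x)$ for $|k|\le n$, so $g_j$ lies in the group generated by the orbit of $x$.

If $\alpha^k=\Ad g$ with $k\ge1$, then $g,x,\alpha(x),\dots,\alpha^{k-1}(x)$ generate $N$. But $N$ is not finitely generated.
\end{proof}

\section{Analysis of $C^*(N\rtimes\Z)$}\label{analysis}

In this section $\alpha$ is any automorphism of $N$ with no inner non-zero power, and $G=N\rtimes_\alpha\Z$. We grade $C^*(G)$ by $\Z$. The fixed point algebra of the corresponding circle action is $C^*(N)$, which we identify with $\W^+$ by Theorem~\ref{mainthm1}. The generator of $\Z$ is a homogeneous unitary normalizing $\W$. So $J=\W\rtimes_\alpha\Z$ is an ideal of $C^*(G)$, with quotient $C^*(\Z)=C(\T)$. We first establish \eqref{introext}.

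\begin{lemma}\label{ideal}
The ideal $J$ is essential and is isomorphic to $\W$.
\end{lemma}

\begin{proof}
If $cJ=0$, then $\Phi_0(c^*c)\W=0$. Since $\W$ is essential in $\W^+$ and $\Phi_0$ is faithful, $c=0$.

The group von Neumann algebra $L(N)$ is a factor, as $N$ is infinite and simple, so it is the weak closure of $\W$. Suppose that $k\neq0$ and that a unitary $v=\sum_gv_gg\in L(N)$ implements $\alpha^k$. The square-summable function $g\mapsto|v_g|$ is invariant under the action $h\cdot g=\alpha^k(h)gh\inv$ of $N$, so this action has a finite orbit. Since $N$ has no proper subgroup of finite index, it has a fixed point $g$. Then $\alpha^k=\Ad g$, contrary to assumption. Thus all non-zero powers of $\alpha$ are strongly outer on $\W$.

Let $\rho$ be the shift on $U=\bigotimes_\Z M_2$. Its non-zero powers are outer on the weak closure of $U$, so $U\rtimes_\rho\Z$ is simple, nuclear and monotracial. By Theorem~\ref{Wfacts}(2) and (3), $\alpha$ is outer conjugate to the automorphism $\mathrm{id}\otimes\rho$ of $\W\otimes U\cong\W$. Therefore $J\cong\W\otimes(U\rtimes_\rho\Z)\cong\W$.
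\end{proof}

The estimate for extensions in \cite{WZ} already gives $\dimnuc C^*(G)\le3$. Finite decomposition rank does not pass to extensions, as the Toeplitz algebra shows, so we need a model for $C^*(G)$. Let $h\in\W$ be strictly positive of norm one; its spectrum is $[0,1]$. Bounded continuous functions on $(0,1]$, applied to $h$, give multipliers of $\W$. Put
\[u=\exp(i/h)\in M(\W)\quad\text{and}\quad E=C^*(\W,u).\]

\begin{lemma}\label{model}
The ideal $\W$ is essential in $E$, with $E/\W\cong C(\T)$, and $\dr E\le1$.
\end{lemma}

\begin{proof}
The ideal is essential because $E\subseteq M(\W)$. If $f\in C(\T)$ and $f(u)\in\W$, then $f(e^{i/s})\to0$ as $s\to0$, so $f=0$. Hence $E/\W\cong C(\T)$.

The algebra $C^*(h,u)$ is $C(Y)$, where
\[Y=\{(s,e^{i/s}):0<s\le1\}\cup(\{0\}\times\T).\]
This is a union of a circle and countably many closed arcs, so $\dim Y=1$. For $0<\delta<1$, let $\W_\delta$ be the hereditary subalgebra of $\W$ generated by $(h-\delta)_+$, and let $Y_\delta$ be the part of $Y$ where $s<\delta$. Exactly one point of $Y$ has $s=\delta$. So every function on $Y$ is the sum of a constant, a function vanishing for $s\le\delta$, and a function in $C_0(Y_\delta)$. The second summand lies in $\W_\delta$ and the third annihilates $\W_\delta$. It follows that
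\[C^*(\W_\delta,h,u)\cong(\W_\delta\oplus C_0(Y_\delta))^+,\]
which has decomposition rank at most one. These algebras increase as $\delta$ decreases, and their union is dense in $E$.
\end{proof}

\begin{prop}\label{iso}
$C^*(G)\cong E$, and $\dr C^*(G)=\dimnuc C^*(G)=1$.
\end{prop}

\begin{proof}
Let $E_0$ be the preimage in $E$ of $C_0(\T\setminus\{1\})$. By Lemmas~\ref{ideal} and~\ref{model}, each of $I(G)$ and $E_0$ has an essential ideal isomorphic to $\W$ with quotient $C_0(\R)$. By Theorem~\ref{LinNg} they are isomorphic, and so are their unitizations $C^*(G)$ and $E$. Since $C(\T)$ is a quotient of $E$, we have $1\le\dimnuc E\le\dr E\le1$.
\end{proof}

We are ready to answer Question~\ref{question}.

\begin{thm}\label{mainthm3}
There is a two-generated, torsion-free, elementary amenable group $G$ which contains $\Z^n$ for every $n$ and satisfies
\[\dr C^*(G)=\dimnuc C^*(G)=1.\]
In particular, $G$ has infinite Hirsch length and is not virtually nilpotent.
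\end{thm}

\begin{proof}
Take $\alpha$ from Theorem~\ref{mainthm2} and let $G=N\rtimes_\alpha\Z$. This group is generated by $x$ and the generator of $\Z$. It is torsion-free and elementary amenable because $N$ and $\Z$ are, and $N$ contains every $\Z^n$. Proposition~\ref{iso} gives the two dimensions.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
Let $G$ be the group of Theorem~\ref{mainthm3}. The ideal $J$ is simple and essential, so it lies in every non-zero ideal of $C^*(G)$. Hence a unitary representation of $G$ either factors through $\Z$ or is weakly equivalent to the regular representation. This explains why the subalgebras $C^*(\Z^n)\cong C(\T^n)$ force no lower bound on the dimension: the only commutative quotients of $C^*(G)$ are those of $C(\T)$, and the only simple subquotients are $\C$ and $\W$.
\end{example}

\begin{example}\label{ex:fg}
The algebra $C^*(G)$ does not remember that $G$ is finitely generated. Suppose that $t\in N$ normalizes a non-trivial finitely generated subgroup $D$, and that $t^m\in C(D)$ for some $m\ge1$. Let $Q\le N$ be any finitely generated subgroup containing $D$ and $t$, and let $M$ be a multiple of $m$. Use \eqref{diag}, with $\gamma_i=t^i$ for $0\le i<M$, to embed $Q^M\rtimes\Z$ in $N$ over $Q$. Then $z$ acts on $D$ as $t$ does, $z$ normalizes $Q^M$, and $z^M$ centralizes $Q^M$.

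Start from $(\gen x,1)$ and repeatedly replace $(D,t)$ by $(Q^M,z)$, arranging that the groups exhaust $N$ and that $M\to\infty$. In the limit we get an automorphism $\alpha_0$ of $N$ which restricts to the cyclic shift on each of the groups $Q^M$. No power $\alpha_0^k$ with $k\ge1$ has the form $\Ad g$. Indeed, once $g\in Q^M$ and $M>k$, the map $\Ad g$ preserves each factor of $Q^M$ while $\alpha_0^k$ does not. So Proposition~\ref{iso} gives
\[C^*(G)\cong C^*(N\rtimes_{\alpha_0}\Z).\]
Both groups are torsion-free and amenable. The first is two-generated, while the second is not finitely generated, and all of its finitely generated subgroups are virtually abelian. This may be compared with the free products of \cite{CHS}.
\end{example}

\end{document}
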